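\documentclass[10pt]{article}

\usepackage{amssymb,latexsym,amsmath}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\numberwithin{equation}{section}
\newenvironment{Proof}{\par\medskip\noindent{\em Proof.} }{\hspace*{\fill}$\Box$\par\medskip}
\newcommand{\End}{{\rm End}\,}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Der}{{\rm Der}\,}
\newcommand{\ad}{{\rm ad}\,}
\newcommand{\Lie}{{\rm Lie}\,}
\newcommand{\GL}{{\rm GL}}
\newcommand{\Sp}{{\rm Sp}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Kap}{{\mathfrak K}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}

\begin{document}

\title{\bf Root systems of simple Lie algebras of characteristic 2}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a simple Lie algebra over an algebraically closed field of characteristic 2 is classical, or belongs to one of two series of Kaplansky, or has every nonzero character of a torus of maximal dimension as a root. As an application we list the simple Lie algebras of dimension $\le13$.
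\end{abstract}

\section{Introduction}

A catalogue of Lie algebras over finite fields has to begin with the simple algebras over the algebraic closure. H. Strade (\cite{S}) determined these up to dimension 6, and characteristic 2 took up most of his argument. For $p>3$ the simple Lie algebras are known in all dimensions (see \cite{PS}). For $p=2$ there is not even a conjectural list.

The existing results for $p=2$ concern small dimension or small rank. M. Vaughan-Lee (\cite{VL}) classified by computer the simple Lie algebras over $\F_2$ of dimension $\le9$, and B. Eick (\cite{E}) searched for further ones up to dimension 20. S. Skryabin (\cite{Sk}) studied algebras with a Cartan subalgebra of toral rank 1 and excluded absolute toral rank 1. A. Grishkov and P. Zusmanovich (\cite{GZ}) settled a case of absolute toral rank 2, and a classification in this rank, which we do not use, has been announced by A. Grishkov and A. Premet. The 7-dimensional algebras of absolute toral rank 3 are determined in \cite{GGA}.

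In this paper we carry out for $p=2$ the step with which the classification over the complex numbers begins. We determine the possible root systems, with no restriction on dimension or rank. We also determine the algebras themselves whenever some nonzero character fails to be a root.

\bigskip

Let us fix some terminology; general references are \cite{SF} and \cite{PS}. All algebras are finite dimensional, and $F$ is an algebraically closed field of characteristic $p>0$. For a simple Lie algebra $L$ let $G\subset\Der L$ be its $p$-envelope, so that $[G,G]\subset L$. The maximal dimension $r$ of a torus of $G$ is the {\em absolute toral rank} of $L$. A {\em character} of a torus $T$ is a linear form which takes values in $\F_p$ on the toral elements. The characters form an $\F_p$-space $\Gamma$ of dimension $\dim T$, and the roots of $L$ are among them.

Let $p=2$. We call $L$ {\em classical} if it is the quotient by the center of a simply connected Chevalley algebra of type $A_n$ $(n\ge2)$, $D_n$ $(n\ge4)$, $E_6$, $E_7$ or $E_8$. Next consider the following $\F_2$-spaces $\Gamma$, each with a nondegenerate alternating form $\pair{\ }{\ }$ and a subset $\Sigma$.
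\begin{itemize}
\item[(S)] $\Gamma$ is the space of vectors of even weight in $\F_2^n$ modulo the constant vectors contained in it, where $n=3$, $n=5$ or $n\ge7$. The form is the dot product, and $\Sigma$ is the image of the set of vectors of weight 2.
\item[(O)] $\Gamma$ has even dimension $\ge6$ and carries a nondegenerate quadratic form $Q$. The form is the polar form of $Q$, and $\Sigma=\{\alpha\mid Q(\alpha)=1\}$.
\end{itemize}
The {\em Kaplansky algebra} $\Kap(\Sigma)$ of \cite{K} has a basis $(e_\alpha\mid\alpha\in\Sigma)$ with
$$[e_\alpha,e_\beta]=e_{\alpha+\beta}\ \text{ if }\pair\alpha\beta=1,\qquad [e_\alpha,e_\beta]=0\ \text{ otherwise}.$$
In case (S) this is the algebra of symmetric $n\times n$ matrices with zero diagonal.

\begin{theo}\label{main}
Let $L$ be a simple Lie algebra over an algebraically closed field of characteristic $2$, and let $T$ be a torus of maximal dimension $r$ in its $2$-envelope. All root spaces of $L$ with respect to $T$ have the same dimension, and one of the following holds.
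\begin{enumerate}
\item $L$ is classical;
\item $L$ is a Kaplansky algebra $\Kap(\Sigma)$;
\item each of the $2^r-1$ nonzero characters of $T$ is a root.
\end{enumerate}
In particular, $\dim L\ge2^r-1$ unless $L$ is classical or a Kaplansky algebra.
\end{theo}

The three cases overlap in a few small instances. We do not classify the algebras of case 3, which include the Zassenhaus algebras; the theorem reduces the classification problem to them. They grow so fast with $r$, however, that we can list all simple Lie algebras of dimension $\le13$ (Theorem \ref{small}).

\bigskip

The plan is as follows. In Section 2 we attach a Weyl group to a restricted Lie algebra, as the Galois group of the characteristic polynomial of a generic element. This polynomial was studied by Premet (\cite{P}), and the group is a Galois theoretic counterpart of the toral stabilizer of Bois, Farnsteiner and Shu (\cite{BFS}). The main tool is Proposition \ref{ideal}, which produces ideals from invariant subtori. It shows that, for every $p$, the Weyl group of a simple Lie algebra is an irreducible reflection group. For $p=2$ such groups were classified by McLaughlin (\cite{McL}), and in Sections 3--5 we go through his list. The curves in the proof of Proposition \ref{ideal} come from Winter's toral switching (\cite{W}). Section 5 borrows the coordinatization of root graded algebras (cf. \cite{BM}) and the exponentials of extremal elements (cf. \cite{CI}).

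\section{The Weyl group}

In this section $p$ is arbitrary. Let $M\subset\mathfrak{gl}(V)$ be a restricted Lie algebra over $F$, and write $x_s$ for the semisimple part of $x\in M$. Let $T$ be a torus of $M$ of maximal dimension $r$, with space of characters $\Gamma$, and put $H:=C_M(T)$. Then $h_s\in T$ for all $h\in H$, and $\Gamma$ is spanned by the weights of $V$. We identify $T$ with $\Hom(\Gamma,F)$.

For $x\in M$ let $e(x)$ be the dimension of the $\F_p$-span of the eigenvalues of $x$ on $V$. This is the dimension of the torus generated by $x_s$. Hence $r=\max e(x)$.

Let $A$ be the algebra of polynomial functions on $M$, $K$ its field of fractions, and $\xi\in M\otimes A$ the generic element. Let $\Gamma_\xi\subset\bar K$ be the $\F_p$-span of the eigenvalues of $\xi$, and put $R:=A[\Gamma_\xi]$. The domain $R$ is the quotient of the universal splitting algebra of the characteristic polynomial of $\xi$ by a minimal prime. It is therefore graded, with $\Gamma_\xi$ in degree 1. The extension $K(\Gamma_\xi)/K$ is normal. Its automorphism group $W$ acts faithfully on $\Gamma_\xi$, and every element of $R^W$ has a $p$-power in $A$.

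Let $\Omega\supset F$ be an algebraically closed field and $g\in M\otimes\Omega$. A {\em specialization at $g$} is a homomorphism $\rho:R\to\Omega$ extending the evaluation at $g$. As $R$ is finite over the normal domain $A$, specializations at $g$ exist, and any two differ by an element of $W$ (\cite[Chapter V, \S2]{B}). They map the eigenvalues of $\xi$ to those of $g$, with multiplicities. Some homomorphism $R\to F$ is injective on $\Gamma_\xi$, and so $\dim\Gamma_\xi=r$.

The eigenvalues of $h\in H$ are the $\gamma(h_s)$, with $\gamma$ a weight of $V$. Each function $h\mapsto\gamma(h_s)$ has a $p$-power which is a polynomial on $H$. Hence a specialization $\rho_H$ at the generic element of $H$ identifies $\Gamma_\xi$ with $\Gamma$. We fix this identification.

\begin{defi}
The {\em Weyl group} $W(M)=W(M,T)$ is the group $W$, regarded as a subgroup of $\GL(\Gamma)$. For $g\in M$ let $\Theta(g)\in T/W$ be the orbit formed by the restrictions to $\Gamma$ of the specializations at $g$.
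\end{defi}

By construction, $W$ preserves the multiplicities of the weights of $V$, and
\begin{equation}\label{theta}
\Theta(h)=Wh_s\qquad\text{for all }h\in H.
\end{equation}
Since $R$ is finite over $A$, the fibers of $\Theta$ and the sets $\{x\mid e(x)\le j\}$ are closed. If $f$ is a $W$-invariant polynomial function on $T$, then some $p$-power of $f\circ\Theta$ is a polynomial function on $M$.

\begin{lemm}\label{section}
Let $Z$ be a subtorus of $T$ and $M':=C_M(Z)$. Then $W(M')$ is a subgroup of $W(M)$ and acts trivially on $Z$.
\end{lemm}
\begin{Proof}
Let $R'$ and $\rho_H'$ be the data attached to $M'$. A specialization at the generic element of $M'$ is a homomorphism $\rho:R\to R'$. Changing it by an element of $W(M)$, we may assume $\rho'_H\circ\rho=\rho_H$. Then $\rho$ is the identity on $\Gamma$. For $w'\in W(M')$ the map $w'\circ\rho$ is a specialization at the same element. It therefore equals $\rho\circ w$ with $w\in W(M)$, and $w'=w$ on $\Gamma$.

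The weight spaces of $Z$ in $V$ are $M'$-submodules. So $W(M')$ permutes the weights of $T$ occurring in each of them, which means that it does not change the restriction of any weight to $Z$.
\end{Proof}

By a {\em reflection} we mean an element $w\in\GL(\Gamma)$ for which $w-1$ has rank 1. For $p=2$ these are the transvections. The next proof is a standard use of the purity of the branch locus.

\begin{prop}\label{refl}
The group $W(M)$ is generated by reflections.
\end{prop}
\begin{Proof}
We may assume $r\ge2$. Let $W_0$ be the subgroup generated by the reflections in $W$. For large $m$ the field $K(\gamma^{p^m}\mid\gamma\in\Gamma)$ is Galois over $K$ with group $W$. Let $\tilde A$ be the integral closure of $A$ in it. This is a nonnegatively graded domain with $F$ in degree 0, so it has only one maximal ideal above $0\in M$.

Let $\mathfrak P$ be a prime of height 1 in $\tilde A$, lying above the hypersurface $D\subset M$, and put $\Gamma_{\mathfrak P}:=\{\gamma\mid\gamma^{p^m}\in\mathfrak P\}$. Suppose $\dim\Gamma_{\mathfrak P}\ge2$. Then $D$ is an irreducible component of the closed cone $C:=\{x\mid e(x)\le r-2\}$. Hence $D$ contains $0$ and meets $T$ in codimension $\le1$. But $C\cap T$ is a finite union of subspaces of codimension 2. Thus $\dim\Gamma_{\mathfrak P}\le1$.

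An element $w$ of the inertia group of $\mathfrak P$ satisfies $(w-1)\Gamma\subset\Gamma_{\mathfrak P}$, and so lies in $W_0$. Consequently the normal domain $\tilde A^{W_0}$ is unramified over $A$ in codimension 1. By the Zariski--Nagata theorem (\cite[Expos\'e X, 3.1]{SGA}) it is \'etale over $A$. Having a single point above $0$, it equals $A$. This gives $W_0=W$.
\end{Proof}

\begin{prop}\label{ideal}
Let $T_1$ be a $W$-stable subtorus of $T$, and let $t\in T$ be a toral element with $wt-t\in T_1$ for all $w\in W$. Then $M$ has a restricted ideal $J$ such that
$$[t,M]\subset J\qquad\text{and}\qquad h_s\in T_1\ \text{ for all }h\in J\cap H.$$
\end{prop}
\begin{Proof}
Let $Y$ be the set of toral elements $t'\in M$ with $\Theta(t')=Wt$. As $\Theta$ takes only finitely many values on toral elements, $Y$ is a union of connected components of the variety of toral elements. Let $J$ be the span of all differences $t'-t''$ with $t',t''\in Y$.
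\\[2mm]
(1) Let $t'\in Y$ and $[t',b]=ib$ with $i\in\F_p^*$. Jacobson's formula gives $(t'+b)^p=t'+b+b^p$, and $b^p$ commutes with $t'$ and $b$. Therefore
$$t'(z):=t'+\sum_{j\ge0}(zb)^{p^j}\in M\otimes F[[z]]$$
is toral. Since $t'(0)=t'$, it is an $F[[z]]$-point of $Y$. A linear form which is constant on $Y$ is thus constant along $t'(z)$, and so it annihilates $b$. Hence $b\in J$.

This proves $[Y,M]\subset J$. In particular, $J$ is an ideal containing $[t,M]$. It is restricted, because $(t'-t'')^p\equiv t'-t''\pmod{[Y,M]}$.
\\[2mm]
(2) Let $\bar\Theta(g)$ be the image of $\Theta(g)$ in $(T/T_1)/W$, and $\bar t$ the image of $t$ in $T/T_1$. Since $\bar t$ is fixed by $W$, translation by multiples of $\bar t$ is defined on $(T/T_1)/W$. We claim that
\begin{equation}\label{shift}
\bar\Theta(g+ct')=\bar\Theta(g)+c\bar t\qquad\text{for all }g\in M,\ t'\in Y,\ c\in F.
\end{equation}
Let $f$ be a $W$-invariant polynomial function on $T/T_1$, and put
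$$\varphi(c):=f\big(\bar\Theta(g+ct')-c\bar t\,\big).$$
The coefficients of the powers of $c$ in $f(x-c\bar t)$ are $W$-invariant polynomials in $x$. So some $p$-power of $\varphi$ is a polynomial in $c$. We show that this polynomial is bounded at infinity.

Regard $c$ as an indeterminate, and let $\cal O$ be the valuation ring of an algebraic closure of $F((c^{-1}))$. A specialization $\rho$ at $t'+c^{-1}g$ takes values in $\cal O$. Its reduction $\rho_0$ is a specialization at $t'$, whence
$$\rho_0|_\Gamma\in Wt\subset t+T_1.$$
Let $\gamma$ be a weight of $V$. Then $\rho(\gamma)$ is an eigenvalue of $t'+c^{-1}g$. Write an eigenvector in an eigenbasis of $t'$, and scale it so that its coordinates lie in $\cal O$ and one of them is 1. The eigenvalue equation in that coordinate gives $\rho(\gamma)-i\in c^{-1}{\cal O}$ for some $i\in\F_p$. Necessarily $i=\rho_0(\gamma)$. By additivity,
$$c\rho(\gamma)-c\rho_0(\gamma)\in{\cal O}\qquad\text{for all }\gamma\in\Gamma.$$
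As $R$ is graded, $c\rho|_\Gamma$ is the restriction of a specialization at $g+ct'$. Hence $\varphi(c)\in\cal O$, and so $\varphi$ is constant. Invariant polynomials separate the orbits of a finite group, and (\ref{shift}) follows.
\\[2mm]
(3) Applying (\ref{shift}) twice, we get $\bar\Theta(g+c(t'-t''))=\bar\Theta(g)$ for all $g\in M$, $c\in F$ and $t',t''\in Y$. Therefore $\bar\Theta(v)=\bar\Theta(0)=0$ for all $v\in J$. For $h\in J\cap H$ equation (\ref{theta}) now shows $h_s\in T_1$.
\end{Proof}

\begin{theo}\label{irr}
Let $L$ be a simple Lie algebra over $F$, and $T$ a torus of maximal dimension in its $p$-envelope $G\subset\mathfrak{gl}(L)$. Then $W(G,T)$ is a nontrivial irreducible subgroup of $\GL(\Gamma)$, generated by reflections. It preserves the dimensions of the root spaces of $L$.
\end{theo}
\begin{Proof}
Engel's theorem shows $T\ne\{0\}$. Let $T_1$ and $t\ne0$ be as in Proposition \ref{ideal}. The ideal $J$ contains the nonzero subspace $[t,L]$ of $L$. Hence it contains $L$, and being restricted it equals $G$. This gives $T_1=T$.

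If $T_1$ is any nonzero $W$-stable subtorus, we may take $t\in T_1$. So $W$ is irreducible. If $W$ were trivial, we could take $T_1=\{0\}$, a contradiction. The other assertions have already been proved.
\end{Proof}

\section{Root systems in characteristic 2}

From now on $p=2$, $L$ is simple, and $G$, $T$, $W$ are as in Theorem \ref{irr}. Since $W\ne1$, we have $r\ge2$. Let $\Delta\subset\Gamma\setminus\{0\}$ be the set of roots. Put $H:=C_G(T)$ and $H_0:=H\cap L$, so that
$$G=H\oplus\bigoplus_{\alpha\in\Delta}L_\alpha,\qquad L=H_0\oplus\bigoplus_{\alpha\in\Delta}L_\alpha.$$
If $t\in T$ is a nonzero toral element and $L_1:=\sum_{\beta(t)=1}L_\beta$, then $L_1+[L_1,L_1]$ is a nonzero ideal (\cite[Lemma 2.1]{S}). Therefore
\begin{equation}\label{gen}
H_0=\sum_{\beta(t)=1}[L_\beta,L_\beta],\qquad L_\alpha=\sum_{\beta(t)=1}[L_\beta,L_{\alpha+\beta}]\quad\text{if }\alpha\in\Delta,\ \alpha(t)=0.
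\end{equation}

By McLaughlin's theorem (\cite{McL}), an irreducible subgroup of $\GL(\Gamma)$ generated by transvections is $\GL(\Gamma)$, or $\Sp(\Gamma)$, or the symmetric group $S_n$ acting as in (S), or the orthogonal group acting as in (O). The first two groups are transitive on $\Gamma\setminus\{0\}$. For these, case 3 of Theorem \ref{main} holds, and all root spaces have the same dimension.

For the rest of this section and in Sections 4 and 5 we assume that $W$ is of type (S) or (O). Then $r\ge4$, or $r=2$ and $W=S_3=\GL(\Gamma)$. We include the latter case for use in Section 6. The transvections in $W$ are exactly the maps
$$\tau_\alpha:\beta\mapsto\beta+\pair\alpha\beta\alpha,\qquad\alpha\in\Sigma.$$
The set $\Sigma$ is a single $W$-orbit and spans $\Gamma$. For distinct $\alpha,\beta\in\Sigma$ one has
\begin{equation}\label{sum}
\alpha+\beta\in\Sigma\iff\pair\alpha\beta=1.
\end{equation}
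For any $\alpha\in\Gamma$ let $\alpha^\vee\in T$ be the toral element with $\beta(\alpha^\vee)=\pair\alpha\beta$ for all $\beta$. On $T$ one has $\tau_\alpha(t)=t+\alpha(t)\alpha^\vee$.

Let $\Lambda$ be a subspace of $\Gamma$. The section $G(\Lambda):=H+\sum_{\alpha\in\Lambda\cap\Delta}L_\alpha$ is the centralizer of the subtorus annihilated by $\Lambda$. Lemma \ref{section} and Proposition \ref{refl} show that
\begin{equation}\label{sec}
W(G(\Lambda))\subset\langle\tau_\alpha\mid\alpha\in\Sigma\cap\Lambda\rangle.
\end{equation}

\begin{lemm}\label{Ialpha}
For every root $\alpha$ there is a restricted ideal $I_\alpha$ of $H$ which contains $x^2$ and $[x,x']$ for all $x,x'\in L_\alpha$, and such that every $h\in I_\alpha$ satisfies
$$h_s\in F\alpha^\vee,\qquad\text{and}\qquad h_s=0\ \text{ if }\alpha\notin\Sigma.$$
\end{lemm}
\begin{Proof}
Take $M:=G(\F_2\alpha)$ and a toral $t\in T$ with $\alpha(t)=1$. Put $T_1:=F\alpha^\vee$ if $\alpha\in\Sigma$, and $T_1:=\{0\}$ otherwise. By (\ref{sec}), Proposition \ref{ideal} applies. As $[t,M]=L_\alpha$, we may set $I_\alpha:=J\cap H$.
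\end{Proof}

For $x,x'\in L_\alpha$ we define scalars $q(x)$ and $B(x,x')$ by
$$(x^2)_s=q(x)\alpha^\vee,\qquad[x,x']_s=B(x,x')\alpha^\vee.$$
They vanish if $\alpha\notin\Sigma$. Put
$$N:=\sum_{\alpha\ne\beta}I_\alpha\cap I_\beta.$$
Each summand is a restricted ideal of $H$ consisting of nilpotent elements, and hence so is $N$. If $h,h'\in H$ commute modulo $N$, then $(h+h')_s=h_s+h'_s$. To see this, pass to high 2-powers and use $T\cap N=\{0\}$.

\begin{lemm}\label{form}
\begin{enumerate}
\item $[I_\alpha,H_0]\subset N$ for every root $\alpha$, and $h\mapsto h_s$ is linear on $H_0$. In particular, $B$ is an alternating bilinear form on each root space.
\item If $\alpha+\beta+\gamma=0$ for roots $\alpha,\beta,\gamma$, and $x\in L_\alpha$, $y\in L_\beta$, $z\in L_\gamma$, then
$$B([x,y],z)=B([y,z],x)=B([z,x],y).$$
\end{enumerate}
\end{lemm}
\begin{Proof}
(1) Equation (\ref{gen}) with $t=\alpha^\vee$ gives $H_0\subset\sum_{\beta\ne\alpha}I_\beta$, and $[I_\alpha,I_\beta]\subset I_\alpha\cap I_\beta$. So $[I_\alpha,H_0]\subset N$ for all $\alpha$, and then $[H_0,H_0]\subset N$.
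\\[2mm]
(2) Taking semisimple parts in the Jacobi identity, we get
$$B([x,y],z)\gamma^\vee+B([y,z],x)\alpha^\vee+B([z,x],y)\beta^\vee=0.$$
Here $\alpha^\vee,\beta^\vee$ are linearly independent and $\gamma^\vee=\alpha^\vee+\beta^\vee$.
\end{Proof}

\begin{lemm}\label{all}
Let $P_\alpha\subset L_\alpha$ $(\alpha\in\Delta)$ be subspaces with $[P_\alpha,L_\beta]\subset P_{\alpha+\beta}$ whenever $\alpha\ne\beta$. Then $P_\alpha=\{0\}$ for all $\alpha$, or $P_\alpha=L_\alpha$ for all $\alpha$.
\end{lemm}
\begin{Proof}
Let $h\in[P_\alpha,L_\alpha]$. For $\beta\ne\alpha$ the Jacobi identity gives
$$[h,L_\beta]\subset[P_{\alpha+\beta},L_\alpha]+[P_\alpha,L_{\alpha+\beta}]\subset P_\beta.$$
By (\ref{gen}), $L_\alpha$ is spanned by products of root vectors for roots different from $\alpha$. Hence $[h,L_\alpha]\subset P_\alpha$ as well. Since root vectors generate $L$, the space $\sum_\alpha P_\alpha+\sum_\alpha[P_\alpha,L_\alpha]$ is an ideal.
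\end{Proof}

By Lemma \ref{form}(2), the radicals of the forms $B|_{L_\alpha}$ satisfy the hypothesis of Lemma \ref{all}. So {\em either $B$ vanishes on every root space, or $B$ is nondegenerate on every root space.} The next two sections treat these cases.

\section{Lie algebras of Kaplansky type}

\begin{theo}\label{kap}
If $B$ vanishes on every root space, then $\Delta=\Sigma$, all root spaces are $1$-dimensional, and $L\cong\Kap(\Sigma)$.
\end{theo}
\begin{Proof}
(1) By (\ref{gen}) and Lemma \ref{form}(1), $H_0$ consists of nilpotent elements. By Engel's theorem, so does the restricted subalgebra generated by $H_0$. This subalgebra contains $[H,H]$. Hence $h\mapsto h_s$ is linear on all of $H$. We write $\gamma(h)$ for $\gamma(h_s)$, and note that $\gamma(h^2)=\gamma(h)^2$.

On each root space $q$ is now additive, and $q(cx)=c^2q(x)$. Thus $q=\lambda^2$ with a linear form $\lambda$. If $\lambda$ vanished on all root spaces, then $H_0\cup\bigcup_\alpha L_\alpha$ would be a Lie set of nilpotent operators, and Jacobson's version of Engel's theorem would make $L$ nilpotent. So $\lambda$ is nonzero on some root space.

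We intend to prove that
\begin{equation}\label{comp}
\lambda([x,y])=\pair\alpha\beta\,\lambda(x)\lambda(y)\qquad\text{for }x\in L_\alpha,\ y\in L_\beta,\ \alpha\ne\beta.
\end{equation}
Put $\gamma:=\alpha+\beta$ and $v:=[x,y]\in L_\gamma$. We may assume $x\ne0$.
\\[2mm]
(2) Consider the case $\pair\alpha\beta=0$. If $\gamma\notin\Sigma$, then $\lambda(v)=0$. Otherwise (\ref{sum}) allows us to assume $\alpha\notin\Sigma$. Put $M:=G(\F_2\alpha+\F_2\beta)$. By (\ref{sec}), $W(M)\subset\langle\tau_\beta,\tau_\gamma\rangle$. Both $\tau_\beta$ and $\tau_\gamma$ fix $\beta^\vee$.

Choose a toral $t\in T$ with $\alpha(t)=1$ and $\gamma(t)=0$. Proposition \ref{ideal} applies to $M$, $t$ and $T_1:=F\beta^\vee$. The ideal $J$ contains $x$, hence $v$ and $v^2$. Therefore $(v^2)_s\in F\beta^\vee\cap F\gamma^\vee=\{0\}$, and $\lambda(v)=0$.
\\[2mm]
(3) Consider the case $\pair\alpha\beta=1$. Put
$$g:=x+y,\qquad h:=x^2+y^2,\qquad c:=\gamma(h)=q(x)+q(y).$$
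Then $g^2=h+v$. For $j\ge0$ write $(g^4+cg^2)^{2^j}=k_j+v_j$ with $k_j\in H$ and $v_j\in L_\gamma$. Explicitly,
\begin{align*}
k_0&=h^2+ch+v^2,&v_0&=[h,v]+cv,\\
k_{j+1}&=k_j^2+v_j^2,&v_{j+1}&=[k_j,v_j].
\end{align*}
As $\gamma(\gamma^\vee)=0$, we have $\gamma(k_j)=0$ for all $j$. The subalgebra $\{k\in H\mid\gamma(k)=0\}$ acts nilpotently on $L_\gamma$, and so $v_m=0$ for $m:=\dim L_\gamma$.

Thus $k_m$ is a polynomial in $g$ and commutes with $g$. Since $x$ and $y$ lie in different root spaces, it commutes with $x$. This gives $\alpha(k_m)=0$. On the other hand, $\alpha(h)=q(y)$ and $\alpha(\gamma^\vee)=1$, whence
$$\alpha(k_0)=q(x)q(y)+q(v),\qquad\alpha(k_{j+1})=\alpha(k_j)^2+\lambda(v_j)^2.$$
We obtain
\begin{equation}\label{par}
\big(q(x)q(y)+q(v)\big)^{2^m}=\sum_{j=0}^{m-1}\lambda(v_j)^{2^{m-j}}.
\end{equation}
Now replace $x$ by $zx$ with $z\in F^*$. The left hand side of (\ref{par}) is multiplied by $z^{2^{m+1}}$. By the recursion, $k_j$ becomes a polynomial in $z$ with only even exponents, and $v_j$ one with only odd exponents. Hence every exponent of $z$ on the right hand side is an odd multiple of $2^{m-j}$ for some $j\ge0$. None of these equals $2^{m+1}$. Therefore $q(v)=q(x)q(y)$, and (\ref{comp}) is proved.
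\\[2mm]
(4) By (\ref{comp}), the spaces $P_\alpha:=\ker(\lambda|_{L_\alpha})$ satisfy the hypothesis of Lemma \ref{all}. By (1) they are all zero. So the root spaces are 1-dimensional and $\Delta\subset\Sigma$. As $\Delta$ is $W$-stable, $\Delta=\Sigma$, and (\ref{gen}) gives $H_0=\{0\}$. Choose $e_\alpha\in L_\alpha$ with $\lambda(e_\alpha)=1$. Then (\ref{comp}) is the multiplication table of $\Kap(\Sigma)$.
\end{Proof}

\section{Lie algebras of classical type}

In this section $B$ is nondegenerate on every root space. Then $\Delta\subset\Sigma$, and hence $\Delta=\Sigma$. The root spaces have a common dimension $d$, which is even. The map $H_0\to T$, $h\mapsto h_s$, is onto, and so
\begin{equation}\label{dim}
\dim L\ge r+d\,|\Sigma|.
\end{equation}
By (\ref{sum}),
\begin{equation}\label{commute}
[L_\alpha,L_\beta]=\{0\}\qquad\text{if }\alpha\ne\beta\text{ and }\pair\alpha\beta=0.
\end{equation}

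\begin{lemm}\label{unit}
Every root space $L_\alpha$ contains an element $x$ with $q(x)\ne0$. For such an $x$, the map $\ad x:L_\beta\to L_{\alpha+\beta}$ is bijective whenever $\pair\alpha\beta=1$.
\end{lemm}
\begin{Proof}
The subalgebra $[L_\alpha,L_\alpha]$ acts nilpotently on $L_\alpha$, because $\alpha(\alpha^\vee)=0$. So it annihilates some $u\ne0$. Choose $u'\in L_\alpha$ with $B(u,u')\ne0$. As $[u^2,u']=[u,[u,u']]=0$, the elements $u^2$ and $u'^2$ commute. By Lemma \ref{form}(1), both commute with $[u,u']$ modulo $N$. Hence
$$q(u+u')=q(u)+q(u')+B(u,u'),$$
and $q$ does not vanish on $L_\alpha$. For the second assertion note that $x^2$ has the single eigenvalue $q(x)$ on $L_\beta$ and on $L_{\alpha+\beta}$.
\end{Proof}

\begin{prop}\label{square}
Assume $d=2$ or $r\ge4$. Then $x^2=q(x)\alpha^\vee$ for all $\alpha\in\Delta$ and $x\in L_\alpha$.
\end{prop}
\begin{Proof}
By (\ref{gen}), the spaces $L_\beta$ with $\pair\alpha\beta=1$ generate $L$. So it suffices to show that $x^2$ acts as a scalar on each of them. Fix such a root $\beta$.
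\\[2mm]
(1) Suppose $d=2$. For $y\in L_\beta$, Lemma \ref{form}(2) gives
$$B([x^2,y],y)=B([x,y],[x,y])=0.$$
Thus every $y\in L_\beta$ is an eigenvector of $x^2$, and $x^2$ acts as a scalar.
\\[2mm]
(2) Suppose $r\ge4$. There is $\delta\in\Sigma$ with $\delta\ne\alpha$, $\pair\alpha\delta=0$ and $\pair\beta\delta=1$. In case (S), if $\alpha$ and $\beta$ have supports $\{1,2\}$ and $\{2,3\}$, take the support $\{3,4\}$. In case (O), take $\delta:=\alpha+\epsilon$, where $\epsilon\ne0$ is a singular vector orthogonal to $\alpha$ and $\beta$.

Put $\mu_1:=\alpha+\beta$, $\mu_2:=\beta$, $\mu_3:=\delta$. Then $\pair{\mu_i}{\mu_j}=1$ for $i\ne j$, and $\mu_1+\mu_2+\mu_3\ne0$. Write $V_i:=L_{\mu_i}$ and $L_{ij}:=L_{\mu_i+\mu_j}$. In what follows $\{i,j,k\}=\{1,2,3\}$.

Let $E_{ij}\subset\Hom(V_j,V_i)$ be the space of restrictions of the operators $\ad x$, $x\in L_{ij}$. Lemma \ref{unit} shows that $E_{ij}$ contains a bijection. Applied to an element of $V_j$, it also shows that $L_{ij}\to E_{ij}$ is injective. So $\dim E_{ij}=d$.

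By (\ref{commute}), $L_{ij}$ annihilates $V_k$. Hence, for $u\in L_{ij}$ and $v\in L_{jk}$, the element $[u,v]$ acts on $V_k$ as $(\ad u)(\ad v)$. This gives $E_{ij}E_{jk}\subset E_{ik}$, and equality holds for dimension reasons. Therefore
$$E_{12}E_{21}E_{12}=E_{12}E_{21}E_{13}E_{32}=E_{12}E_{23}E_{32}=E_{13}E_{32}=E_{12},$$
and likewise $E_{21}E_{12}E_{21}=E_{21}$. Consequently,
$${\cal A}:=E_{12}E_{21}\oplus E_{12}\oplus E_{21}\oplus E_{21}E_{12}$$
is an associative subalgebra of $\End(V_1\oplus V_2)$.

Fix $x_0\in L_\alpha=L_{12}$ with $q(x_0)\ne0$. It acts as an invertible element of $\cal A$ which interchanges $V_1$ and $V_2$. The subalgebras $E_{12}E_{21}$ and $E_{21}E_{12}$ thus contain invertible operators on $V_1$ and $V_2$, respectively, and so they contain the projections $e_1$ and $e_2$.

Let $*$ be the adjoint with respect to the orthogonal sum of the forms $B$ on $V_1$ and $V_2$. By Lemma \ref{form}(2), the elements of $L_\alpha$ act as selfadjoint operators. Hence ${\cal A}^*={\cal A}$, and $L_\alpha$ acts faithfully as the set
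$$\{a+a^*\mid a\in e_1{\cal A}e_2\}.$$
Lemma \ref{Ialpha} yields:
\begin{equation}\label{single}
x^2\text{ and }[x,x']\text{ have a single eigenvalue on }V_1\oplus V_2\quad(x,x'\in L_\alpha).
\end{equation}
The eigenvalue of $[x,x']$ is $B(x,x')$.
\\[2mm]
(3) Suppose the radical of $\cal A$ is nonzero. Multiplying by $x_0$ if necessary, we find a nonzero element of it in $e_1{\cal A}e_2$. Then some nonzero $x\in L_\alpha$ acts as an element of the radical, and all $[x,x']$ act nilpotently. This contradicts the nondegeneracy of $B$. So $\cal A$ is semisimple.

If $e=e^*$ is a central idempotent of $\cal A$, then $ex_0$ is the action of an element of $L_\alpha$. Applying (\ref{single}) to its square, we get $e\in\{0,1\}$. By the structure theory of algebras with involution (\cite[\S2]{KMRT}), two cases remain:
\begin{itemize}
\item[(a)] ${\cal A}=\End U\times(\End U)^{\rm op}$, with the exchange involution;
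\item[(b)] ${\cal A}=\End U$, and $*$ is the adjoint for a nondegenerate symmetric bilinear form $(\ ,\ )$ on $U$.
\end{itemize}
Put $U_i:=e_iU$. As $x_0$ interchanges $U_1$ and $U_2$, they have the same dimension $l$. Statement (\ref{single}) also holds for the action on $U$.
\\[2mm]
(4) In case (a), $L_\alpha$ acts on $U$ by all pairs of maps $a:U_2\to U_1$, $b:U_1\to U_2$. If $l\ge2$, choose $a,b$ of rank 1 with $ab$ not nilpotent. Then the square of the corresponding element is singular but not nilpotent, contrary to (\ref{single}). So $l=1$. Now $x^2$ is a scalar on $U$ and is selfadjoint. Hence it is a scalar in $\cal A$.

In case (b), $U_1\perp U_2$, and $L_\alpha$ acts by all $a+a^*$ with $a\in\Hom(U_2,U_1)$. If $l=1$, the square of such an operator is a scalar. Let $l\ge2$, and suppose the form is not alternating, say $(u,u)=1$ for some $u\in U_2$. Choose $v,v'\in U_1$ spanning a nondegenerate plane. The operators
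$$z\mapsto(z,u)v+(z,v)u,\qquad z\mapsto(z,u)v'+(z,v')u$$
come from $L_\alpha$. Their commutator is $z\mapsto(z,v')v+(z,v)v'$. It vanishes on $U_2$ and is invertible on $Fv+Fv'$, contrary to (\ref{single}).

So the form is alternating. If $l>2$, let $a$ map a hyperbolic plane of $U_2$ isometrically into $U_1$ and annihilate its orthogonal complement. Then $(a+a^*)^2$ is an idempotent different from 0 and 1, again contrary to (\ref{single}). Thus $l=2$. With respect to symplectic bases, $(a+a^*)^2$ is then the scalar $\det a$.
\end{Proof}

\begin{theo}\label{cla}
If $B$ is nondegenerate on every root space, and $d=2$ or $r\ge4$, then $L$ is classical.
\end{theo}
\begin{Proof}
Proposition \ref{square} gives $[x,x']=B(x,x')\alpha^\vee$ for $x,x'\in L_\alpha$. So $H_0=T$, and $q$ is a quadratic form on $L_\alpha$ with polar form $B$. In particular, $L_\alpha$ is spanned by the vectors $x$ with $q(x)=0$.
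\\[2mm]
(1) Fix such an $x$ and put $X:=\ad x$, so that $X^2=0$. Extend $B(x,\cdot)$ to $L$ by letting it vanish on $T$ and on the other root spaces. We claim that
\begin{equation}\label{ext}
[Xy,Xz]=B(x,[y,z])\,x+B(x,y)\,Xz+B(x,z)\,Xy\qquad\text{for all }y,z\in L.
\end{equation}
Both sides are bilinear and symmetric in $y,z$. The left hand side equals $X[Xy,z]$.
\\[2mm]
(i) Let $y\in T$. The left hand side is $\alpha(y)X^2z=0$, and the right hand side is $2\alpha(y)B(x,z)x=0$.
\\[2mm]
(ii) Let $y\in L_\alpha$ and $z\in L_\gamma$. Then $Xy=B(x,y)\alpha^\vee$ and $B(x,[y,z])=0$. If $\gamma=\alpha$, both sides vanish. If $\gamma\ne\alpha$, the left hand side is $\pair\alpha\gamma B(x,y)Xz$ and the right hand side is $B(x,y)Xz$. These agree by (\ref{commute}).
\\[2mm]
(iii) Let $y\in L_\beta$ and $z\in L_\gamma$ with $\beta,\gamma\ne\alpha$. The right hand side is $B(x,[y,z])x$.

If $\beta+\gamma=\alpha$, then $[Xy,z]=B(x,[y,z])\gamma^\vee$ by Lemma \ref{form}(2), and $\pair\alpha\gamma=1$ by (\ref{sum}). This gives (\ref{ext}).

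Otherwise we must show $[Xy,Xz]=0$, and by (\ref{commute}) we may assume $\pair\alpha\beta=\pair\alpha\gamma=1$. If $\beta=\gamma$, the claim follows from $B(Xy,Xz)=B(y,X^2z)=0$. If $\beta\ne\gamma$ and $\pair\beta\gamma=0$, then $\alpha+\beta$ and $\alpha+\gamma$ are distinct and orthogonal, and (\ref{commute}) applies. If $\pair\beta\gamma=1$, then $\alpha+\beta$ and $\gamma$ are distinct and orthogonal, so that $[Xy,z]=0$.
\\[2mm]
(2) For $c\in F$ put
$$\sigma_c(y):=y+cXy+c^2B(x,y)x.$$
Compare the powers of $c$ in $\sigma_c([y,z])$ and in $[\sigma_c(y),\sigma_c(z)]$. The terms of degree 1 agree because $X$ is a derivation, and those of degree 2 agree by (\ref{ext}). The terms of degree 3 and 4 vanish because $X^2=0$ and $[x,x]=0$. Hence $\sigma_c$ is a nonzero endomorphism of the simple algebra $L$, that is, an automorphism.

Let $\bf G$ be the identity component of the reduced algebraic group of automorphisms of $L$. Differentiating $c\mapsto\sigma_c$ at $0$ gives $X\in\Lie\bf G$. The elements $x$ under consideration generate $L$, and so
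$$\ad L\subset\Lie{\bf G}\subset\Der L.$$
It follows that $L$ is a faithful irreducible $\bf G$-module. Thus $\bf G$ is reductive. Its center consists of scalars and is therefore trivial, and so $\bf G$ is semisimple.

If ${\bf G}_i$ is a simple factor of $\bf G$, then $[\Lie{\bf G}_i,\ad L]$ is a nonzero ideal of $\ad L$ contained in $\Lie{\bf G}_i$. Hence $\ad L\subset\Lie{\bf G}_i$. Since different factors commute, $\bf G$ is simple, and $L$ is isomorphic to an ideal of $\Lie\bf G$. In characteristic 2, every nonabelian composition factor of the Lie algebra of a simple algebraic group is classical in the sense of Section 1 (\cite{Hi}, \cite{Ho}). This proves the theorem.
\end{Proof}

\noindent{\em Proof of Theorem \ref{main}.} If $W=\GL(\Gamma)$ or $W=\Sp(\Gamma)$, we have seen that case 3 holds. Otherwise $W$ is of type (S) or (O) with $r\ge4$, and Theorem \ref{kap} or Theorem \ref{cla} applies. In all cases the roots form a single $W$-orbit, so the root spaces have equal dimension.\hspace*{\fill}$\Box$

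\section{Simple Lie algebras of dimension $\le13$}

We use one further result. By \cite{GGA}, a 7-dimensional simple Lie algebra of absolute toral rank 3 over $F$ is isomorphic to the Zassenhaus algebra $W(1;\underline3)^{(1)}$ or to the Hamiltonian algebra $H_2$ of that paper. These two algebras are not isomorphic.

\begin{theo}\label{small}
Let $L$ be a simple Lie algebra of dimension $\le13$ over an algebraically closed field of characteristic $2$. Then $L$ is isomorphic to exactly one of the following.
\begin{enumerate}
\item $W(1;\underline2)^{(1)}$, of dimension $3$;
\item $W(1;\underline3)^{(1)}$ or $H_2$, of dimension $7$;
\item $\mathfrak{sl}(3)$, of dimension $8$;
\item the algebra of symmetric $5\times5$ matrices with zero diagonal, of dimension $10$.
\end{enumerate}
\end{theo}
\begin{Proof}
The classical algebras other than $\mathfrak{sl}(3)$ have dimension $\ge14$. The only Kaplansky algebras of dimension $<21$ are those of type (S) with $n=3$ and $n=5$. By Theorem \ref{main} we may therefore assume that all nonzero characters are roots, of common multiplicity $d$. Then $d(2^r-1)\le13$, and $r\in\{2,3\}$.

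Suppose $r=3$. Then $d=1$, and (\ref{gen}) gives $H_0=\{0\}$. So $\dim L=7$, and \cite{GGA} applies.

Suppose $r=2$. Then $W=S_3$. If $B$ vanishes, Theorem \ref{kap} shows that $L$ is the 3-dimensional Kaplansky algebra. If $B$ is nondegenerate, then $d$ is even, and (\ref{dim}) gives $2+3d\le13$. Hence $d=2$, and $L$ is classical by Theorem \ref{cla}.

Only one algebra of dimension 3 has occurred, and it must be $W(1;\underline2)^{(1)}$.
\end{Proof}

\begin{coro}
Let $L$ be a simple Lie algebra of dimension $\le13$ over a finite field $k$ of characteristic $2$. Then one of the following holds.
\begin{enumerate}
\item $L\cong W(k'|1;\underline2)^{(1)}$, the $3$-dimensional simple algebra over an extension field $k'$ of $k$ of degree $\le4$;
\item $L$ is a $k$-form of one of the four algebras of dimension $7$, $8$ or $10$ in Theorem \ref{small}.
\end{enumerate}
\end{coro}
\begin{Proof}
The centroid $k'$ of $L$ is a finite field, and $L\otimes_{k'}\bar k$ is simple. Hence $\dim_{k'}L\in\{3,7,8,10\}$. In the last three cases $k'=k$ for dimension reasons. In the first case apply \cite[Theorem 3.1]{S}.
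\end{Proof}

So over every finite field of characteristic 2 there is exactly one simple Lie algebra in each of the dimensions 3, 6, 9 and 12, and there is none in dimension 11 or 13. For $k=\F_2$ and dimension $\le9$ this agrees with \cite{VL}. Over an algebraically closed field of characteristic 2 the numbers of isomorphism classes are as follows.

\begin{center}
\begin{tabular}{l|ccccccccccc}
$\dim L$&3&4&5&6&7&8&9&10&11&12&13\\ \hline
simple algebras&1&0&0&0&2&1&0&1&0&0&0
\end{tabular}
\end{center}

\end{document}
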